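# SLE curves with $\kappa<2$ inside planar Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The range of a planar Brownian motion is known to contain curves of $\mathrm{SLE}_\kappa$ type for every $\kappa\in[2,8/3]$. The endpoints of this interval correspond to the loop-erasure and the outer boundary, and Cai asked whether any other value of $\kappa$ can occur. We show that the answer is yes. There exists $\kappa_0<2$ such that, for each $\kappa\in[\kappa_0,2]$, one can couple a planar Brownian motion with an $\mathrm{SLE}_\kappa$ so that the former contains a rescaled copy of a prescribed segment of the latter. The proof attaches to the growing curve a random collection of Brownian paths and shows that its law decreases in the stochastic order. The main step is an inequality for increasing functions of a Brownian excursion.

## 1 Introduction

A traveler who has to cross a planar Brownian trace without stepping off it has many routes to choose from. One is to keep to the outer edge. Another is to follow the path in the order in which it was drawn, skipping every loop. Both routes are Schramm–Loewner evolutions (SLE), of dimensions $4/3$ and $5/4$ respectively.

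Since the second route has no loops left to remove, one might guess that it is the smoothest SLE in the trace. We will show that there are smoother ones.

### 1.1 Overview

Lawler, Schramm, and Werner showed that the outer boundary of a Brownian path is a form of $\mathrm{SLE}_{8/3}$ [LSW03] and that loop-erased random walk converges to $\mathrm{SLE}_2$ [LSW04]. Zhan constructed an $\mathrm{SLE}_2$ loop-erasure of Brownian motion in the continuum [Zha11]. Conversely, one recovers the Brownian path from $\mathrm{SLE}_2$ by attaching the loops of a Brownian loop soup which it meets [LW04, SS18, BS26].

Cai [Cai26] recently interpolated between these two cases. For $\lambda\in(0,1]$, he constructs a random set, the *loop-catcher*, which becomes a Brownian excursion when one attaches the loops of a soup of intensity $\lambda$. Its boundary is an $\mathrm{SLE}_\kappa(\kappa-2)$ process, and $\kappa$ runs through $[2,8/3)$ as $\lambda$ varies. He also proves that there is no loop-catcher for $\lambda>1$, so the construction stops at $\kappa=2$. He then asks [Cai26, Section 1.6] whether planar Brownian motion contains $\mathrm{SLE}_\kappa$-type curves for any other value of $\kappa$. Theorem 1.1 answers this question.

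The question is related to the *percolation dimension* of the trace, which is the infimum of the Hausdorff dimensions of the arcs that it contains. The problem of determining it goes back to Burdzy [Bur90]; see also the open problems in [MP10]. Loop-erasure gives the upper bound $5/4$, and an SLE with $\kappa<2$ gives a smaller one.

We will sample the curve first and follow a candidate for the conditional law of the remaining randomness as the curve grows. Couplings of SLE with the Gaussian free field are constructed by showing that such a candidate is a martingale [Dub09, SS13, MS16]. Ours will only be a *supermartingale* when tested against increasing functions. By Strassen's theorem, this is enough to produce an inclusion.

### 1.2 Background and setting

We refer to [Law05] for the facts in this subsection. Let $\mathbf H$ be the upper half-plane and put
$$p(z)=\operatorname{Im}(-1/z),\qquad G(z,w)=\frac1\pi\log\left|\frac{z-\bar w}{z-w}\right|.$$
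Thus $G$ is the occupation density of Brownian motion killed on $\mathbf R$. If $\mathbf P_z$ is the law of this process, the excursion measure at $x\in\mathbf R$ is $n_x=\lim_{\epsilon\to0}\epsilon^{-1}\mathbf P_{x+i\epsilon}$. We use three other measures on paths.

- The *Brownian excursion* $B$ from $x$ to $\infty$ is the Doob transform of $n_x$ by $\operatorname{Im}z$. We write $\mathbf E_x$ for its expectation, and take $x=0$ unless we say otherwise.
- The *bubble measure* $\beta$ is the Doob transform of $n_0$ by $p$. If $\operatorname{rad}(\ell)=\max|\ell|$, then $\beta[\operatorname{rad}\ge r]=r^{-2}$.
- The *loop measure* is $\mu=\int_{\mathbf C}dz\int_0^\infty\frac{dT}{2\pi T^2}\,\mathbf P_{z,T}$, where $\mathbf P_{z,T}$ is the law of the Brownian bridge from $z$ to $z$ of duration $T$. It is invariant under rerooting. We write $T(\ell)$ for the duration of $\ell$.

Let $\eta$ be a chordal $\mathrm{SLE}_\kappa$ in $\mathbf H$ from $0$ to $\infty$ with $\kappa\le2$. It is a simple curve [RS05]. Let $W$ be its driving function, $(\mathcal F_t)$ its filtration, and $\Omega_t=\mathbf H\setminus\eta[0,t]$. The centered Loewner maps $f_t\colon\Omega_t\to\mathbf H$ solve $df_t=2f_t^{-1}dt-dW_t$, where $f_t^{-1}$ means $1/f_t$ in this formula only.

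Let $\beta_t$ be the pullback of $\beta$ by $f_t$. The bubble decomposition of Lawler and Werner [LW04] states that, as measures on unrooted loops in $\mathbf H$,
$$\mu\big(d\ell;\ \eta\text{ first meets }\ell\text{ at a time in }dt\big)=2\,\beta_t(d\ell)\,dt.\tag{1.1}$$

We identify a path with its range when convenient. A function $F$ of closed sets is *increasing* if $F(K)\le F(K')$ whenever $K\subseteq K'$. All functions are assumed measurable. The letters $c,C$ denote positive constants, which are universal unless we say otherwise.

### 1.3 Main results

**Theorem 1.1.** *There exists $\kappa_0\in(0,2)$ such that the following holds for all $\kappa\in[\kappa_0,2]$ and $0<s<t<\infty$. One can couple a standard planar Brownian motion $X$ with a chordal $\mathrm{SLE}_\kappa$ curve $\eta$ so that, almost surely, there exist $z\in\mathbf C$ and $r>0$ with*
$$z+r\,\eta[s,t]\subseteq X[0,1].$$

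Since $\mathrm{SLE}_\kappa$ has dimension $1+\kappa/8$ [RS05, Bef08], we obtain the following.

**Corollary 1.2.** *The percolation dimension of the planar Brownian trace is almost surely at most $1+\kappa_0/8<5/4$.*

The value of $\kappa_0$ given by our proof is very close to $2$. We do not determine the full set of possible values of $\kappa$, or decide whether the percolation dimension equals $1$.

Theorem 1.1 follows from a coupling in the half-plane which involves no rescaling.

**Theorem 1.3.** *There exist $\kappa_0\in(0,2)$ and $T_0<\infty$ such that the following holds for all $\kappa\in[\kappa_0,2]$. Let $B$ be a Brownian excursion from $0$ to $\infty$, and let $\mathcal L$ be an independent Poisson process of loops with intensity*
$$\tfrac14\min\big(1,T_0/T(\ell)\big)\,\mathbf 1_{\{\ell\cap\mathbf R\ne\emptyset\}}\,\mu(d\ell).$$
*Then $(B,\mathcal L)$ can be coupled with an $\mathrm{SLE}_\kappa$ curve $\eta$ so that $\eta(0,1]\subseteq B\cup\bigcup_{\ell\in\mathcal L}\ell$ almost surely.*

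Only finitely many loops of $\mathcal L$ meet a given compact subset of $\mathbf H$. Indeed, the $\mu$-mass of the loops of duration in $[T,2T]$ which meet both this set and $\mathbf R$ is bounded for large $T$ and decays faster than any power of $T$ for small $T$.

The idea behind Theorem 1.3 is as follows. Consider an excursion in $\Omega_t$ from $\eta(t)$ to $\infty$. When $\kappa=2$, its averaged law evolves only by losing bubbles at the tip. For other $\kappa$ there is one more term, namely $\kappa/2-1$ times the second derivative of the law in the starting point. Our last main result shows that this term can be paid for with discarded bubbles and a few discarded loops.

**Theorem 1.4.** *There exist $\epsilon_0\in(0,1)$ and $C_0\ge1$ with the following property. Let $F$ be a bounded increasing function which depends only on the part of its argument outside some neighborhood of $0$, and put*
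$$\Delta(K)=\mathbf E_0[F(B\cup K)-F(B)].$$
*For $\zeta\in\mathbf H$, let $X,X'$ be independent Brownian motions started from $\zeta$ and stopped on $\mathbf R$. Let $\mathcal G_\zeta$ be an event for $(X,X')$, depending measurably on $\zeta$, with probability at least $1-\epsilon_0$. Then*
$$-\,\partial_x^2\,\mathbf E_x[F(B)]\Big|_{x=0}\le C_0\int\Delta(\ell)\,\beta(d\ell)+C_0\int_{\mathbf H}\mathbf E_\zeta\big[\Delta(X\cup X');\mathcal G_\zeta\big]\frac{d\zeta}{|\zeta|^4}.\tag{1.2}$$

### 1.4 Outline

Section 2 collects facts about Brownian paths in half-disks and proves a maximal inequality. Section 3 proves Theorem 1.4, and Section 4 deduces Theorems 1.3 and 1.1. The argument of Section 3 has three parts.

1. We write the second derivative in (1.2) as $\mathbf E[qF]$, where $q$ is a weight of order $\rho^{-2}$ associated with a small radius $\rho$. We then move this weight to larger and larger radii.
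2. Where the excursion is away from $\mathbf R$, we average the weight by resampling the initial part of the excursion. The error is controlled by bubbles.
3. Where the excursion stays close to $\mathbf R$, bubbles rarely meet it. There the weight is non-negative, and we use $X$ and $X'$ to spread it over other paths.

## 2 Brownian paths in half-disks

### 2.1 Construction and basic properties

Let $D_\rho=\{z\in\mathbf H:|z|<\rho\}$, let $\tau_\rho$ be the first time at which a path has modulus $\rho$, and write $z=re^{i\theta}$. Suppose that $|x|<\rho$. Under $n_x$, the occupation density before time $\tau_\rho$ is $\frac2\pi H_\rho(x,z)$, where
$$H_\rho(x,z)=\operatorname{Im}\Big(-\frac1{z-x}-\frac{z}{\rho^2-xz}\Big),$$
and the argument of the path at time $\tau_\rho$ has density
$$\frac{2}{\pi\rho}\sum_{k\ge1}k\,(x/\rho)^{k-1}\sin k\theta.\tag{2.1}$$
Let $H_\rho(z)$ and $J_\rho(z)$ be the values of $H_\rho(x,z)$ and $\partial_x^2H_\rho(x,z)$ at $x=0$, extended by $0$ outside $D_\rho$. In $D_\rho$ we have
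$$H_\rho=(r^{-1}-r\rho^{-2})\sin\theta,\qquad J_\rho=2(r^{-3}-r^3\rho^{-6})\sin3\theta,$$
$$\psi_\rho:=J_\rho/H_\rho=2\,(r^{-2}+\rho^{-2}+r^2\rho^{-4})\,(3-4\sin^2\theta).\tag{2.2}$$
We use (2.2) to define $\psi_\rho$ for $r=\rho$ as well. Let
$$\mathcal C_\phi=\{z\in\mathbf H:\phi\le\arg z\le\pi-\phi\}.$$
It will be important that $\psi_\rho\ge0$ outside the cone $\mathcal C_{\pi/3}$.

Let $\mathbf I_\rho^z$ be the law of the Brownian path from $0$ to $z$ in $D_\rho$, that is, the time reversal of the $H_\rho$-process started from $z$. We abbreviate $D=D_{16}$. Let $G_D$ be the Green's function of $D$, and let $\mathbf B^{w,z}$ be the law of the Brownian bridge from $w$ to $z$ in $D$, that is, the $G_D(\cdot,z)$-process started from $w$. We write $B[S,\infty)$ for the shifted path $B(S+\cdot)$.

We use two standard decompositions [Law05, Chapter 5]. First, given $B[\tau_\rho,\infty)$, the reversal of $B[0,\tau_\rho]$ is an $H_\rho$-process. If $S>0$ is a stopping time for this reversal, then
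$$\text{given }B[S,\infty),\text{ the path }B[0,S]\text{ has law }\mathbf I_\rho^{B(S)}.\tag{2.3}$$
Since $J_\rho$ is harmonic, $\psi_\rho$ is a bounded martingale along an $H_\rho$-process stopped on hitting a circle $\{|z|=R\}$.

Second, for $a<16$ and $z\in D$,
$$\tfrac2\pi H_{16}(z)\,\mathbf I_{16}^z[f;\tau_a<\infty]=\int_{\{\tau_a<\infty\}}n_0(d\gamma)\,G_D(\gamma(\tau_a),z)\,\mathbf B^{\gamma(\tau_a),z}\big[f(\gamma[0,\tau_a]\oplus\cdot)\big],\tag{2.4}$$
where $\oplus$ denotes concatenation. The analogous identity for total masses, with starting point $x$ and $a=1$, is
$$\tfrac2\pi\big(H_{16}(x,z)-H_1(x,z)\big)=n_x\big[G_D(\gamma(\tau_1),z);\tau_1<\infty\big].$$
Evaluating this identity and its second derivative at $x=0$, and using (2.1), we get
$$\mathbf I_{16}^z[\tau_1<\infty]=\frac{H_{16}-H_1}{H_{16}}(z),\qquad \mathbf I_{16}^z\big[\psi_1(\gamma(\tau_1));\tau_1<\infty\big]=\frac{J_{16}-J_1}{H_{16}}(z).\tag{2.5}$$

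### 2.2 A maximal inequality

A Brownian path does not hit a prescribed point. It can nevertheless supply a bridge to a *random* point, provided the law of that point is spread out enough. We say that a measure $m$ has *linear growth with constant $M$* if every disk of radius $\epsilon$ has mass at most $M\epsilon$.

**Lemma 2.1.** *Let $h>0$ be harmonic in $D$, and let $\mathbf E^h_w$ be the expectation for the $h$-process in $D$ started from $w$. Let $m$ be a measure on $D$ whose restriction to each compact set has linear growth. Suppose that $\int G_D(w,z)\,m(dz)\le h(w)$ for $m$-almost every $w$. Then for every increasing $f\ge0$ and every $w\in D$,*
$$\int m(dz)\,G_D(w,z)\,\mathbf B^{w,z}[f]\le e\,h(w)\,\mathbf E_w^h[f].$$

*Proof.* Let $Y$ be the $h$-process and $\tau$ its lifetime. By the Revuz correspondence and the associated Palm formula [Rev70, FPY93], there is a continuous additive functional $A$ such that, for all non-negative path functionals $f_1,f_2$,
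$$h(w)\,\mathbf E^h_w\int_0^\tau f_1(Y[0,s])\,f_2(Y[s,\tau))\,dA_s=\int m(dz)\,G_D(w,z)\,\mathbf B^{w,z}[f_1]\,\mathbf E_z^h[f_2].$$
(When $m$ has a density, $dA_s=(m/h)(Y_s)\,ds$.) Taking $f_1=f_2=1$ shows that $\mathbf E_z^h[A_\tau]\le1$ for $m$-almost every $z$. Hence $\mathbf E^h_z[e^{-A_\tau}]\ge e^{-1}$ for these $z$, by Jensen's inequality.

Now take $f_1=f$ and $f_2=e^{-A_\tau}$. Since $f(Y[0,s])\le f(Y)$ and $\int_0^\tau e^{-(A_\tau-A_s)}dA_s\le1$, the left side is at most $h(w)\mathbf E^h_w[f]$. ∎

We will check the hypothesis using the next estimate. Let $d(z)=\operatorname{dist}(z,\partial D)$.

**Lemma 2.2.** *If $m$ is a measure on $D$ with linear growth constant $M$, then $\int G_D(w,z)\,d(z)^{-1}m(dz)\le CM$ for all $w\in D$.*

*Proof.* Let $U$ be either $\mathbf H$ or the disk $\{|z|<16\}$, and let $\delta=\operatorname{dist}(\cdot,\partial U)$. Since $d$ is the smaller of these two distances, it suffices to prove the bound with $\delta$ in place of $d$. The explicit formula for $G_U$ gives
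$$G_D(w,z)\le G_U(w,z)\le\frac1{2\pi}\log\Big(1+\frac{4\delta(w)\delta(z)}{|w-z|^2}\Big).\tag{2.6}$$
If $|z-w|\ge\delta(w)/2$, then $G_D(w,z)/\delta(z)\le\delta(w)/|w-z|^2$. Otherwise $\delta(z)$ is comparable to $\delta(w)$, and $G_D(w,z)/\delta(z)\le C\delta(w)^{-1}\log(4\delta(w)/|w-z|)$. Summing over dyadic annuli about $w$ shows that each region contributes at most $CM$. ∎

## 3 Moving the starting point of an excursion

In this section we prove Theorem 1.4. For $R<\rho$, let $L(\rho,R)$ be the last time before $\tau_\rho$ at which $|B|=R$. Put $\Lambda=10^5$.

**Definition 3.1.** Let $R\in[3\rho/8,\rho/2]$ and $L=L(\rho,R)$. A function $q$ of the path $B$ is a *$(\rho,R)$-charge* if

1. $|q|\le\Lambda\rho^{-2}$,
2. $\mathbf E\big[q\mid B[L,\infty)\big]=\psi_\rho(B(L))$, and
3. $q\ge0$ on the event $\{B(L)\notin\mathcal C_{\pi/3}\}$.

We will replace a charge at radius $\rho$ by one at radius $16\rho$ without increasing $\mathbf E[qF]$ by much. By scaling it is enough to treat $\rho=1$. In the next two subsections we fix $F$ and the events $\mathcal G_\zeta$ as in Theorem 1.4, together with a $(1,R')$-charge $q$.

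Let $\phi_0\in(0,\pi/8]$ be a small universal constant, to be chosen in Lemma 3.4. For $R\in[6,8]$ and $\phi\in[\phi_0,2\phi_0]$, put
$$L'=L(1,R'),\qquad L=L(16,R),\qquad \mathcal A=\{B\text{ visits }\mathcal C_\phi\text{ during }[L',L]\}.$$
Note that $L'<\tau_1<L$. The martingale property of $\psi_1$ gives $\mathbf E[q\mid B[\tau_1,\infty)]=\psi_1(B(\tau_1))$. Therefore (2.3) and (2.5) imply that
$$\mathbf E\big[q\mid B[L,\infty)\big]=\psi_{16}(B(L)).\tag{3.1}$$
So $q$ already has the conditional mean of a $(16,R)$-charge. We have to correct its size and its sign, and we treat $q\mathbf 1_{\mathcal A}$ and $q\mathbf 1_{\mathcal A^c}$ separately.

### 3.1 The bulk regime

**Lemma 3.2.** *There exist $R\in[6,8]$, $\phi\in[\phi_0,2\phi_0]$, and a function $q_1$ of $B$ with the following properties. We have $|q_1|\le45$, and $q_1\ge0$ on $\{B(L)\notin\mathcal C_{\pi/3}\}$. The functions $q_1$ and $q\mathbf 1_{\mathcal A}$ have the same conditional mean given $B[L,\infty)$. Finally,*
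$$\mathbf E[q_1F]\le\mathbf E[q\mathbf 1_{\mathcal A}F]+C\int_{\{1/4\le\operatorname{rad}\le32\}}\Delta\,d\beta,$$
*where $C$ depends only on $\phi_0$.*

*Proof.* Constants in this proof may depend on $\phi_0$. For now, fix any $R$ and $\phi$. Let $S$ be the last time in $(0,L]$ at which $B\in\mathcal C_\phi$. It exists because $B$ visits the cone at arbitrarily small times. It is a stopping time for the reversal of $B[0,\tau_{16}]$, and $\mathcal A=\{L'\le S\}$. The point $z=B(S)$ lies in $\mathcal C_{\phi_0}\cap D$, and
$$\text{either }S=L\text{ and }|z|=R,\quad\text{or}\quad\arg z\in\{\phi,\pi-\phi\}.\tag{3.2}$$
Let $\mathcal H$ be the $\sigma$-algebra generated by $B[S,\infty)$ and $\mathcal A$, and set $q_1=\mathbf 1_{\mathcal A}\mathbf E[q\mid\mathcal H]$. Since $B[L,\infty)$ is $\mathcal H$-measurable, $q_1$ has the required conditional mean.

*Step 1: size and sign.* The path $B[L',\infty)$ determines whether $\mathcal A$ occurs, and on $\mathcal A$ it determines $B[S,\infty)$. We may therefore replace $q$ by $\psi_1(B(L'))$ in the definition of $q_1$.

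Condition on $B[S,\infty)$, so that $\gamma=B[0,S]$ has law $\mathbf I_{16}^z$. There are two cases, and the conditioning determines which one holds.

(a) Suppose that $|z|<1$ and that, after time $S$, the path visits $\{|\cdot|=R'\}$ before $\{|\cdot|=1\}$. Then $\mathcal A$ occurs if and only if $\gamma$ reaches modulus $1$. By (2.5), on $\mathcal A$ we have
$$q_1=\frac{J_{16}-J_1}{H_{16}-H_1}(z)=2r^2\,\frac{1-16^{-6}}{1-16^{-2}}\,(3-4\sin^2\theta),\qquad z=re^{i\theta}.$$

(b) Otherwise $|z|\ge R'\ge3/8$, and $\mathcal A$ occurs for every $\gamma$. The paths $\gamma$ which reach modulus $1$ contribute $(J_{16}-J_1)(z)/H_{16}(z)$ to $q_1$, by (2.5). The remaining paths have total probability $H_1(z)/H_{16}(z)$ and conditional law $\mathbf I_1^z$. For them $L'$ is the last visit of $\gamma$ to $\{|\cdot|=R'\}$, so by the martingale property of $\psi_1$ they contribute $J_1(z)/H_{16}(z)$. Thus $q_1=\psi_{16}(z)$.

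In both cases, $q_1$ equals $3-4\sin^2\theta$ times a number in $[0,15]$. Hence $|q_1|\le45$. By (3.2), it can be negative only if $S=L$ and $B(L)\in\mathcal C_{\pi/3}$.

*Step 2: the error.* Let $\bar F=\mathbf E[F\mid\mathcal H]$. Then
$$\mathbf E[q_1F]-\mathbf E[q\mathbf 1_{\mathcal A}F]=\mathbf E\big[q\mathbf 1_{\mathcal A}(\bar F-F)\big]\le2\Lambda\,\mathbf E\big[\mathbf 1_{\mathcal A}(\bar F-F)^+\big].\tag{3.3}$$
Put $g_B(K)=F(B\cup K)-F(B)$, which is non-negative and increasing in $K$. Since $\gamma\oplus B[S,\infty)\subseteq B\cup\gamma$ for any path $\gamma$ from $0$ to $z$, on $\mathcal A$ we have
$$\bar F-F\le\mathbf I_{16}^z[g_B\mid\tau_1<\infty]\ \text{ in case (a)},\qquad \bar F-F\le\mathbf I_{16}^z[g_B]\ \text{ in case (b)}.$$
In case (a), $(H_{16}-H_1)(z)=(1-16^{-2})\operatorname{Im}z\ge c\,d(z)$. In case (b), $H_{16}(z)\ge c\,d(z)$ because $z\in\mathcal C_{\phi_0}$ and $|z|\ge3/8$. In either case,
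$$\mathbf 1_{\mathcal A}(\bar F-F)^+\le C\,\frac{H_{16}(z)}{d(z)}\,\mathbf I_{16}^z\big[g_B;\tau_{1/4}<\infty\big].\tag{3.4}$$

*Step 3: averaging over $R$ and $\phi$.* Fix the path $B$, choose $(R,\phi)$ uniformly, and let $m$ be the resulting law of $z$. By (3.2), for each $a\in(0,16]$ the restriction of $m$ to $\{|z|\ge a\}$ has linear growth with constant $C/a$.

Let $w\in\mathcal C_{\phi_0}\cap D$. We apply Lemma 2.2 to the region $|z|\ge|w|/2$. In the region $|z|<|w|/2$ we have $d(z)=\operatorname{Im}z$, so $G_D(w,z)/d(z)\le C/|w|$ by (2.6). Together these give
$$\int\frac{G_D(w,z)}{d(z)}\,m(dz)\le\frac C{|w|}\le C'H_{32}(w).$$
Thus Lemma 2.1 applies to the measure $m/(C'd)$ with $h=H_{32}$.

The restriction of $\beta$ to bubbles in $D_{32}$ is the Doob transform of $n_0$ by $H_{32}$. Use (2.4) with $a=1/4$, and apply Lemma 2.1 to the function $g_B(\gamma[0,\tau_{1/4}]\cup\cdot)$ with starting point $\gamma(\tau_{1/4})$. This yields
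$$\int m(dz)\,\frac{H_{16}(z)}{d(z)}\,\mathbf I_{16}^z\big[g_B;\tau_{1/4}<\infty\big]\le C\int_{\{1/4\le\operatorname{rad}\le32\}}g_B\,d\beta.$$
Now take the expectation over $B$. By (3.3) and (3.4), the claimed inequality holds on average over $(R,\phi)$. It therefore holds for some $(R,\phi)$. ∎

### 3.2 The near-boundary regime

On $\mathcal A^c$ we have $B(L')\notin\mathcal C_\phi$, so $q\mathbf 1_{\mathcal A^c}\ge0$. We will move this mass to other paths on which $F$ is not much larger.

Define a Markov kernel $\Pi(B,dB')$ as follows. Choose $u\in[2,3]$ and $v\in[4,5]$ independently and uniformly, and put
$$z_1=B(\tau_u),\qquad z_2=B(L(16,v)).$$
Then replace $B[\tau_u,L(16,v)]$ by an independent path $\omega$ with law $\mathbf B^{z_1,z_2}$. By (2.3) and (2.4), this resamples a segment of $B$ from its conditional law given the rest. Hence $\Pi$ is reversible for the law of $B$. It leaves $B[L,\infty)$ unchanged, because $R>v$.

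Let $Q$ be the disk of radius $1/2$ about $i$, and put
$$\Gamma(B)=\frac1{|Q|}\int_Q\mathbf E_\zeta\big[F(B\cup X\cup X')-F(B);\,\mathcal G_\zeta\big]\,d\zeta,$$
where the expectation is over $X,X'$ only. The next lemma determines $\epsilon_0$.

**Lemma 3.3.** *There are universal constants $\epsilon_0,c_1>0$ such that, if each $\mathcal G_\zeta$ has probability at least $1-\epsilon_0$, then for almost every $B$,*
$$\Pi\big(B,\{B':F(B')\le F(B)+\Gamma(B)/\epsilon_0\}\big)\ge c_1.$$

*Proof.* Fix $B$. Let $f(K)$ be the indicator of the event that $F(B\cup K)>F(B)+\Gamma(B)/\epsilon_0$. This is an increasing function of $K$. Markov's inequality gives
$$\frac1{|Q|}\int_Q\mathbf E_\zeta[f(X\cup X')]\,d\zeta\le2\epsilon_0.$$
The same bound holds if $X$ and $X'$ are stopped on leaving $D$.

Since $|z_1|=u$ and $|z_2|=v$, the laws of $z_1$ and $z_2$ have linear growth with constant $2$. Also $d(z_j)=\operatorname{Im}z_j$. By Lemma 2.2, we may apply Lemma 2.1 with $h=1$ to each of these laws multiplied by $c/\operatorname{Im}z$. Doing so once for $X$ and once for $X'$, we get
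$$\mathbf E_{u,v}\int_Q\frac{G_D(z_1,\zeta)\,G_D(\zeta,z_2)}{\operatorname{Im}z_1\operatorname{Im}z_2}\,\big(\mathbf B^{\zeta,z_1}\otimes\mathbf B^{\zeta,z_2}\big)[f]\,d\zeta\le C\epsilon_0.\tag{3.5}$$

Let $\mathcal T$ be the time that $\omega$ spends in $Q$. Splitting $\omega$ at such a time and reversing the first part shows that
$$\int_QG_D(z_1,\zeta)\,G_D(\zeta,z_2)\,\big(\mathbf B^{\zeta,z_1}\otimes\mathbf B^{\zeta,z_2}\big)[f]\,d\zeta=G_D(z_1,z_2)\,\mathbf B^{z_1,z_2}[\mathcal Tf].$$
The points $z_1,z_2$ are bounded away from each other, from $Q$, and from $\{|z|=16\}$. The boundary Harnack principle therefore gives
$$G_D(z_1,z_2)\asymp\operatorname{Im}z_1\operatorname{Im}z_2,\qquad G_D(z_j,\zeta)\asymp\operatorname{Im}z_j\quad(\zeta\in Q).\tag{3.6}$$

Write $\Pi[\cdot]$ for the expectation over $u,v,\omega$. Then (3.5) implies that $\Pi[\mathcal Tf(\omega)]\le C\epsilon_0$. The splitting identity with $f=1$ gives $\Pi[\mathcal T]\ge c$. Moreover,
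$$\mathbf B^{z_1,z_2}[\mathcal T^2]=2\iint_{Q^2}\frac{G_D(z_1,\zeta)G_D(\zeta,\zeta')G_D(\zeta',z_2)}{G_D(z_1,z_2)}\,d\zeta\,d\zeta'\le C.$$
Choose $\epsilon_0$ small enough that $\Pi[\mathcal T;f(\omega)=0]\ge c/2$. By Cauchy–Schwarz, $\Pi[f(\omega)=0]\ge c_1$ for a universal $c_1>0$. Since $B'\subseteq B\cup\omega$, the lemma follows. ∎

**Lemma 3.4.** *If $\phi_0$ is small enough, then for all $R\in[6,8]$ and $\phi\in[\phi_0,2\phi_0]$ there is a function $q_2$ of $B$ with the following properties. We have $0\le q_2\le100$. The functions $q_2$ and $q\mathbf 1_{\mathcal A^c}$ have the same conditional mean given $B[L,\infty)$. Finally,*
$$\mathbf E[q_2F]\le\mathbf E[q\mathbf 1_{\mathcal A^c}F]+\Lambda\epsilon_0^{-1}\,\mathbf E[\Gamma(B)].$$

*Proof.* Let $\widetilde\Pi(B,\cdot)$ be $\Pi(B,\cdot)$ conditioned on the event in Lemma 3.3, so that $\widetilde\Pi\le\Pi/c_1$. Take the positive measure with density $q\mathbf 1_{\mathcal A^c}$ with respect to the law of $B$, and push it forward by $\widetilde\Pi$. By the reversibility of $\Pi$, the result has a density $q_2$, and
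$$0\le q_2(B')\le\Lambda c_1^{-1}\,\Pi(B',\mathcal A^c).$$
The last two claims follow because $\widetilde\Pi$ preserves $B[L,\infty)$ and increases $F$ by at most $\Gamma(B)/\epsilon_0$.

It remains to bound $\Pi(B',\mathcal A^c)$. The resampled segment lies between the times $L'$ and $L$. So the new path can be in $\mathcal A^c$ only if $\omega$ avoids $\mathcal C_\phi$. By symmetry we may assume that $z_1$ and $z_2$ both lie in the sector $\{0<\arg z<\phi\}$.

With $k=\pi/\phi$, the Green's function of this sector is $G(z_1^k,z_2^k)$. We have $\operatorname{Im}(z_j^k)\le k|z_j|^{k-1}\operatorname{Im}z_j$ and $|z_1|\le\frac34|z_2|$. By (2.6) and (3.6), the probability that $\omega$ stays in the sector is at most
$$\frac{G(z_1^k,z_2^k)}{G_D(z_1,z_2)}\le Ck^2(3/4)^k.$$
This is at most $100c_1/\Lambda$ once $\phi_0$ is small. ∎

### 3.3 Proof of Theorem 1.4

Fix $\phi_0$ as in Lemma 3.4, and then take $R$ and $\phi$ from Lemma 3.2. Since $45+100\le\Lambda/16^2$, the two lemmas and (3.1) show that $q_1+q_2$ is a $(16,R)$-charge.

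By scaling, every $(\rho,R')$-charge $q$ therefore gives rise to a charge $\tilde q$ at radius $16\rho$ with
$$\mathbf E[\tilde qF]\le\mathbf E[qF]+C\int_{\{\rho/4\le\operatorname{rad}\le32\rho\}}\Delta\,d\beta+C\int_{\rho Q}\mathbf E_\zeta\big[\Delta(X\cup X');\mathcal G_\zeta\big]\frac{d\zeta}{|\zeta|^4}.\tag{3.7}$$

To start the iteration, take $\rho$ so small that $F(B)$ depends only on $B[\tau_\rho,\infty)$. By (2.2), the function $q^{(0)}=\psi_\rho(B(L(\rho,\rho/2)))$ is a $(\rho,\rho/2)$-charge. By (2.1) and the martingale property of $\psi_\rho$,
$$\partial_x^2\,\mathbf E_x[F]\big|_{x=0}=\mathbf E\big[\psi_\rho(B(\tau_\rho))F\big]=\mathbf E[q^{(0)}F].$$

Applying (3.7) repeatedly produces charges $q^{(n)}$ at the radii $16^n\rho$. Since $F$ is bounded and $|q^{(n)}|\le\Lambda(16^n\rho)^{-2}$, we have $\mathbf E[q^{(n)}F]\to0$. Each bubble appears in at most two of the error terms, and the disks $16^n\rho\,Q$ are disjoint. Summing over $n$ gives (1.2). ∎

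## 4 Proofs of main theorems

We now construct the random sets $Z_t$. Each consists of an excursion from the tip of $\eta$ together with a stock of loops. Some of the bubbles lost by the excursion are added to the stock, and the rest account for the first term in (1.2). Loops leave the stock at a rate which accounts for the second term.

### 4.1 The supermartingale

For $z\in\Omega_t$, put
$$Y_t=\operatorname{Im}f_t,\qquad p_t=p\circ f_t,\qquad\Upsilon_t=Y_t/|f_t'|,\qquad G_t(z,w)=G(f_t(z),f_t(w)).$$
Set $p_t=\Upsilon_t=0$ outside $\Omega_t$. By Koebe's theorem, $\Upsilon_t(z)$ is within a factor $2$ of $\operatorname{dist}(z,\partial\Omega_t)$. The Loewner equation gives (see also [MS16, Section 3.3])
$$\partial_tY_t=-2p_t,\qquad\partial_t\log\Upsilon_t=-4p_t^2,\qquad\partial_tG_t(z,w)=-\tfrac4\pi\,p_t(z)p_t(w).\tag{4.1}$$
Itô's formula gives
$$dp_t(z)=\partial_x\,p(f_t(z)-x)\big|_{x=0}\,dW_t+\big(\tfrac\kappa2-1\big)\,\partial_x^2\,p(f_t(z)-x)\big|_{x=0}\,dt.\tag{4.2}$$
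For $\kappa=2$, the process $p_t(z)$ is the chordal form of the Poisson kernel observable of [LSW04].

By Beurling's estimate there is a universal $M\ge1$ such that the following holds for all $t$ and $z\in\Omega_t$. With probability at least $1-\epsilon_0/2$, a Brownian motion from $z$ exits $\Omega_t$ before time $M^2\Upsilon_t(z)^2$ and within distance $M\Upsilon_t(z)$ of $z$. Put
$$b=7M,\qquad T_0=8b^2,\qquad\kappa_0=2-\frac{2}{e\,b^2C_0}.$$
From now on, $\kappa\in[\kappa_0,2]$.

For a loop $\ell$ of duration $T$, define
$$a_t(\ell)=\frac1T\int_0^Tp_t(\ell(s))^2\,\mathbf 1\big\{\sqrt T\le b\,\Upsilon_t(\ell(s))\le e\sqrt T\big\}\,ds,$$
$$w_t(\ell)=\tfrac14\min(1,T_0/T)-\int_0^ta_s(\ell)\,ds.$$
Let $\mathbf 1_t(\ell)$ be the indicator that $\ell$ meets $\partial\Omega_t$. The stock of loops will have intensity $\nu_t=w_t\mathbf 1_t\,\mu$, and loops will be removed from it at the rate $\alpha_t=a_t\mathbf 1_t\,\mu$. The next lemma says that the stock is never overdrawn and that it supplies enough paths.

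**Lemma 4.1.** *For $t\in[0,1]$ we have $0\le w_t\le1/4$. Moreover, given $\eta[0,t]$, there are events $\mathcal G_\zeta$ as in Theorem 1.4 such that, for every increasing $g\ge0$,*
$$\int g\big(f_t(\ell\cap\Omega_t)\big)\,\alpha_t(d\ell)\ge\frac1{e\,b^2}\int_{\mathbf H}\mathbf E_\zeta\big[g(X\cup X');\mathcal G_\zeta\big]\frac{d\zeta}{|\zeta|^4}.$$

*Proof.* The indicator in $a_t$ confines $\log\Upsilon_t$ to an interval of length $1$. So (4.1) gives $\int_0^1a_t\,dt\le1/4$.

Suppose now that $T\ge T_0$ and $b\Upsilon_t(z)\ge\sqrt T$. Then $\operatorname{Im}z=\Upsilon_0(z)\ge\sqrt T/b$, so
$$Y_t(z)^2\ge(\operatorname{Im}z)^2-4\ge T/(2b^2).$$
Since $p_t\le1/Y_t$, we obtain $a_t\le2b^2/T=T_0/(4T)$. This proves the first claim.

By rerooting invariance, the left side of the second claim equals
$$\int_{\Omega_t}dz\,p_t(z)^2\int_{b^2\Upsilon_t(z)^2/e^2}^{b^2\Upsilon_t(z)^2}\frac{dT}{2\pi T^2}\,\mathbf P_{z,T}\big[g(f_t(\ell\cap\Omega_t))\,\mathbf 1_t(\ell)\big].$$
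Under $\mathbf P_{z,T}$, run the loop forwards and backwards from $z$ until it exits $\Omega_t$. Suppose that this takes times $s,s'$ and ends at points $y,y'$. Let $\mathcal G$ be the event that both paths satisfy the two conditions in the definition of $M$. For two independent Brownian motions, $\mathcal G$ has probability at least $1-\epsilon_0$.

On $\mathcal G$, the law of the two stopped paths has density
$$\frac{T}{T-s-s'}\exp\Big(-\frac{|y-y'|^2}{2(T-s-s')}\Big)$$
with respect to that of two independent stopped Brownian motions. This density is at least $1/e$, because $T\ge6M^2\Upsilon_t(z)^2$.

The measure $dT/(2\pi T^2)$ has mass at least $(b\Upsilon_t(z))^{-2}$ on the range of integration. Finally, with $\zeta=f_t(z)$, we have $p_t^2\Upsilon_t^{-2}dz=|\zeta|^{-4}d\zeta$. The claim follows from the conformal invariance of Brownian motion. ∎

Given $\mathcal F_t$, let $B_t$ be a Brownian excursion in $\Omega_t$ from $\eta(t)$ to $\infty$. Let $\mathcal L_t$ be a conditionally independent Poisson process with intensity $\nu_t$, and set
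$$Z_t=B_t\cup\bigcup_{\ell\in\mathcal L_t}\ell.$$
We only use the conditional law of $Z_t$ given $\mathcal F_t$, so we do not need to couple these sets for different $t$. Note that $Z_0$ is the set which appears in Theorem 1.3.

**Proposition 4.2.** *Let $\sigma\le\sigma'\le1$ be stopping times. Let $A$ be a bounded open set with $\overline A\subseteq\Omega_{\sigma'}$ almost surely, and let $F$ be a bounded increasing function such that $F(K)$ depends only on $K\cap A$. Both $A$ and $F$ may depend on $\mathcal F_\sigma$. Then $U_t=\mathbf E[F(Z_t)\mid\mathcal F_t]$ satisfies*
$$\mathbf E[U_{\sigma'}\mid\mathcal F_\sigma]\le U_\sigma.$$

*Proof.* We condition on $\mathcal F_\sigma$ throughout. By localization and bounded convergence, we may assume that $\operatorname{dist}(A,\partial\Omega_t)$ and $\inf_AY_t$ are at least some constant $\rho>0$ for $t\in[\sigma,\sigma']$.

Let $\Psi_t(x)$ be defined like $U_t$, except that the excursion starts from the boundary point which $f_t$ sends to $x$. Put
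$$\Delta_t(\ell)=\mathbf E[F(Z_t\cup\ell)-F(Z_t)\mid\mathcal F_t].$$
We claim that
$$\mathbf E[U_{\sigma'}]-U_\sigma=\mathbf E\int_\sigma^{\sigma'}\Big[\big(\tfrac\kappa2-1\big)\Psi_t''(0)-\int(2-2w_t)\,\Delta_t\,d\beta_t-\int\Delta_t\,d\alpha_t\Big]dt.\tag{4.3}$$

We will prove this for every bounded function $F$ of the total occupation measure of the paths in $A$, with unions read as sums. This suffices, since the support of that measure is $Z_t\cap A$. All paths are parameterized by Brownian time in $\Omega_t$.

First take $F=e^{-V(Z_t)}$. Here $V\ge0$ is continuous and compactly supported in $A$, and $V(\cdot)$ denotes its integral against the occupation measure. Then $U_t=N_tN_t'$, where
$$N_t=\mathbf E\big[e^{-V(B_t)}\mid\mathcal F_t\big],\qquad N'_t=\exp\int\big(e^{-V(\ell)}-1\big)\,\nu_t(d\ell).$$
For functions $h,h'$ on $A$, write
$$\langle h,h'\rangle_t=\frac2\pi\sum_{n\ge1}(-1)^n\int h(z_1)\,h'(z_n)\prod_{j=1}^{n-1}G_t(z_j,z_{j+1})\prod_{j=1}^nV(z_j)\,dz_j.$$
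Suppose that $\|V\|_\infty$ is small. Since $G_t\le G$, the series converges geometrically for bounded $h,h'$, and Kac's moment formula gives
$$N_t=1+\langle p_t,Y_t\rangle_t,\qquad\int\big(e^{-V}-1\big)\,d\beta_t=\langle p_t,p_t\rangle_t.$$

By our localization, the coefficients in (4.1) and (4.2) are bounded on $A$. We may therefore apply Itô's formula to $N_t$ term by term. There are three contributions to the drift.

- The factor $p_t(z_1)$ contributes $\kappa/2-1$ times the second derivative in the starting point.
- The factor $Y_t(z_n)$ contributes $-2\langle p_t,p_t\rangle_t$.
- The factors $G_t$ together contribute $-2\langle p_t,p_t\rangle_t\langle p_t,Y_t\rangle_t$.

The last two add up to $-2N_t\int(e^{-V}-1)\,d\beta_t$.

By (1.1), we have $d\nu_t=(2w_t\beta_t-\alpha_t)\,dt$ on loops which meet $A$. Hence
$$dN_t'=N_t'\Big(\int\big(e^{-V}-1\big)\,d(2w_t\beta_t-\alpha_t)\Big)dt.$$
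The product rule now gives (4.3) for this choice of $F$.

Both sides of (4.3) are integrals of $F$ against finite signed measures. Indeed, (2.1) shows that $F\mapsto\Psi_t''(0)$ has total variation at most $18\rho^{-2}$. The bubbles which meet $A$ have $\beta_t$-mass at most $\rho^{-2}$. Finally, $\int_0^1a_t\,dt\le w_0$, and the loops of diameter at least $\rho$ which meet $A$ have finite mass under $w_0\mu$. The Laplace functionals of the two signed measures agree for small $V$, hence for all $V$ by analyticity. So the measures agree, and (4.3) follows.

Now let $F$ be as in the statement. Fix $t$ and condition on $\mathcal F_t$. Averaging $F$ over $\mathcal L_t$ and changing coordinates by $f_t$ produces a bounded increasing function of the excursion in $\mathbf H$. This function does not depend on the part of its argument in $D_\rho$. We apply Theorem 1.4 to it, with the events from Lemma 4.1, and obtain
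$$-\Psi_t''(0)\le C_0\int\Delta_t\,d\beta_t+e\,b^2C_0\int\Delta_t\,d\alpha_t.$$
We have $\Delta_t\ge0$, $\;2-2w_t\ge1$, and $0\le1-\kappa/2\le(e\,b^2C_0)^{-1}$. The integrand in (4.3) is therefore non-positive. ∎

### 4.2 Proof of Theorem 1.3

Let $\mathcal K$ be the space of non-empty compact subsets of the Riemann sphere, equipped with the Hausdorff metric. Inclusion is a closed partial order on $\mathcal K$. By Strassen's theorem [Str65, KKO77], two random elements $K_1,K_2$ can be coupled so that $K_1\subseteq K_2$ if
$$\mathbf P[K_1\in\mathcal U]\le\mathbf P[K_2\in\mathcal U]$$
for every closed increasing $\mathcal U\subseteq\mathcal K$. The distance from $K$ to such a set $\mathcal U$ is a decreasing Lipschitz function of $K$. It therefore suffices to prove that
$$\mathbf E\big[F(\eta[0,1])\big]\le\mathbf E\big[F(\overline{Z_0\cap\mathbf H})\big]\tag{4.4}$$
for every increasing $1$-Lipschitz function $F$ on $\mathcal K$. This implies the theorem because $Z_0\cap\mathbf H$ is closed in $\mathbf H$ and $\eta(0,1]\subseteq\mathbf H$.

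Fix an integer $n$ and $\epsilon>0$. Put
$$E_t=\{\eta(j/n):0\le j/n\le t\},\qquad A_t=\{z\in\Omega_t:|z|<1/\epsilon,\ \operatorname{dist}(z,\partial\Omega_t)>\epsilon\},$$
$$u_t=\mathbf E\big[F\big(E_t\cup\overline{Z_t\cap A_t}\big)\mid\mathcal F_t\big].$$
Let $\sigma_0=0$. Let $\sigma_{k+1}$ be the first time after $\sigma_k$ which is a multiple of $1/n$ or at which $\eta$ is at distance $\epsilon/2$ from $\eta(\sigma_k)$. We stop the sequence at time $1$, which is reached after finitely many steps.

On $[\sigma_k,\sigma_{k+1}]$, apply Proposition 4.2 with $E_{\sigma_k}$ and $A_{\sigma_k}$ held fixed. At time $\sigma_{k+1}$ we replace $A_{\sigma_k}$ by the smaller set $A_{\sigma_{k+1}}$, which can only decrease $F$. If $\sigma_{k+1}=j/n$, we also add the point $\eta(j/n)$. This increases $F$ by at most the spherical distance $\delta_j$ from that point to $Z_{j/n}\cap A_{j/n}$. (If this set is empty, we take $\delta_j$ to be the diameter of the sphere.)

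Summing over $k$ and using bounded convergence, we obtain
$$\mathbf E[F(E_1)]\le\mathbf E[u_1]\le u_0+\sum_{j=1}^n\mathbf E[\delta_j]\le\mathbf E\big[F(\overline{Z_0\cap\mathbf H})\big]+\sum_{j=1}^n\mathbf E[\delta_j].$$
The excursion $B_{j/n}$ starts at $\eta(j/n)$ and afterwards lies in $\Omega_{j/n}$. Hence $\mathbf E[\delta_j]\to0$ as $\epsilon\to0$. Sending $\epsilon\to0$ and then $n\to\infty$ proves (4.4). ∎

### 4.3 Proof of Theorem 1.1

By scaling, we may assume that $t=1$. Take the coupling of Theorem 1.3 and enumerate the loops of $\mathcal L$.

The compact set $\eta[s,1]\subseteq\mathbf H$ is covered by $B[1/n,n]$, for some integer $n\ge2$, together with finitely many loops. Each of these loops meets $\mathbf R$, so it spends an interval of time away from $\eta[s,1]$. We may therefore replace a loop $\ell$ of duration $T$ by a piece $\ell[uT,(u+v)T]$, where $u,v\in(0,1)$ are rational and time is taken modulo $T$.

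There are countably many ways to specify $n$, a finite list of distinct loops, and the rationals for each loop. Fix one such specification. Given their durations, the joint law of the specified pieces is absolutely continuous with respect to that of independent Brownian paths whose starting points have Lebesgue measure.

Starting from $0$, join the pieces in order by independent Brownian bridges of duration $1$. Then use Brownian scaling to make the total duration equal to $1$. The law of the resulting path is absolutely continuous with respect to Wiener measure.

Let $X^*$ be the path obtained from the first specification whose pieces cover $\eta[s,1]$. Since there are only countably many specifications, the law of $X^*$ has a density $\varphi$ with respect to Wiener measure. The range of $X^*$ almost surely contains a dilated copy of $\eta[s,1]$.

It remains to find a copy of $X^*$ in a Brownian motion $X$. For $k\ge1$, let $X^k$ be the increment process of $X$ on $[2^{-k},2^{-k+1}]$, rescaled to have duration $1$. These are independent Brownian motions. We select one of them by a Poisson race, as in [LE18]. Let $\xi_1<\xi_2<\cdots$ be the points of an independent Poisson process of unit rate, and let $K$ minimize $\xi_k/\varphi(X^k)$.

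The pairs $(\xi_k/\varphi(X^k),X^k)$ with $\varphi(X^k)>0$ form a Poisson process whose intensity is the product of Lebesgue measure and the law of $X^*$. Thus $X^K$ has the law of $X^*$. Sampling $\eta$ from its conditional law given $X^*=X^K$ produces the required coupling. ∎
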